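\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\EE{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fp{\mathfrak{p}}

\title{Upper bounds on polynomials with any given Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Almost all integer polynomials of degree $n$ have Galois group $S_n$, and smaller groups are expected to occur much less often. We prove a bound of this kind that applies to every permutation group.

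Let $d\geq 4$, and suppose that $G\subseteq S_n$ has no alternating composition factor of degree greater than $d$. We show that $O_n(B^{d+C})$ integer polynomials of degree $n$ and height at most $B$ have Galois group $G$, where $C$ is an absolute constant. The exponent does not depend on $n$, and it is best possible apart from the value of $C$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a permutation group of degree $n\geq2$, and write $\mathrm{ht}(f)$ for the largest absolute value of a coefficient of a polynomial $f$. We study
\[
P_n^*(B;G):=\#\{f\in\Z[x]\text{ separable of degree }n:\ \mathrm{ht}(f)\leq B,\ \mathrm{Gal}(f)\simeq G\},
\]
the isomorphism being one of permutation groups. Let $P_n(B;G)$ be the number of these polynomials that are monic. Hilbert's irreducibility theorem gives $P_n(B;S_n)\sim(2B)^n$. The basic problem is to understand how the exponent of $B$ falls as $G$ becomes smaller, and which feature of $G$ controls it.

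The large sieve \cite{Gallagher} and the method of resolvents \cite{Dietmann} save at most one power of $B$, and Bhargava \cite{Bhargava} proved van der Waerden's conjecture that $P_n(B;G)\ll B^{n-1}$ for all $G\neq S_n$. Lemke Oliver and Thorne \cite{LT} obtained far larger savings for some groups by counting fields first and then the polynomials that define each field. This gives exponents independent of $n$ for regular nilpotent groups, for example. It requires $G$-fields to be very sparse, however, which is not expected if $G$ contains a transposition.

For transitive groups preserving $r$ blocks of size $m$, Bary-Soroker, Ben-Porath, and Matei \cite{BBM}, following Widmer \cite{Widmer}, obtained the exponent $m+r-1+\epsilon$; further families are treated in \cite{BPsubsets}. Very recently, Ben-Porath \cite{BP} applied the uniform Bombieri--Lang theorem of Alp\"oge et al.\ to prove that $P_n(B;G)\ll B^7$ for primitive $G\neq A_n,S_n$, and announced the sharp exponent $\max\{m,r\}$ for the totality of groups with $r$ blocks of size $m$. The general criterion of \cite{BP} also applies to imprimitive groups, but it can lose a power of $B$ at each level of a tower of block systems. For a Sylow $2$-subgroup of $S_{2^l}$ it gives the exponent $l+1+\epsilon$.

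In this paper we show that large alternating composition factors are the only possible source of large exponents. We state two consequences of the general theorem first.

\begin{theorem}\label{thm:factors}
There is an absolute constant $C$ with the following property. If $d\geq4$ and $G\subseteq S_n$ has no composition factor $A_t$ with $t>d$, then
\[
P_n^*(B;G)\ll_n B^{d+C}.
\]
\end{theorem}

This is optimal up to the value of $C$: whenever $d\mid n$, some transitive group satisfying the hypothesis has $P_n(B;G)\gg B^d$ (see Section \ref{sec:examples}). One also obtains a bound in terms of the order of $G$ alone, which the symmetric groups show to be asymptotically sharp.

\begin{theorem}\label{thm:order}
We have $P_n^*(B;G)\ll_n B^{(1+o(1))\log|G|/\log\log|G|}$, where $o(1)$ tends to zero as $|G|\to\infty$, uniformly in the action of $G$.
\end{theorem}

The general theorem counts only those alternating groups that are visible in the block structure. Let $G$ be transitive with point stabilizer $H$. A \emph{step} of $G$ is a pair of subgroups $H\subseteq H'\subsetneq H''\subseteq G$ with $H'$ maximal in $H''$, and its degree is $[H'':H']$. Call the step \emph{alternating} if the normal core of $H''$ in $G$ induces on $H''/H'$ a group containing the alternating group. Let $d(G)$ be the least integer $d\geq4$ such that every alternating step has degree at most $d$.

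\begin{theorem}\label{thm:general}
There is an absolute constant $C$ such that every transitive group $G\subseteq S_n$ satisfies
\[
P_n^*(B;G)\ll_n B^{d(G)+C}.
\]
\end{theorem}

An alternating step of degree $t\geq5$ exhibits $A_t$ as a composition factor of a normal subgroup of $G$. Theorem \ref{thm:general} therefore contains the transitive case of Theorem \ref{thm:factors}.

To prove it, we build the field generated by a root one step at a time. The polynomial defining a step $E/F$ has its coefficients in a box in $F$ of volume $O(B)$. Section \ref{sec:boxes} refines the multiplicity bound of \cite{LT} by showing that such a box spans only a small proportion $\kappa$ of $F$ when the discriminant of $F$ is large. Sections \ref{sec:orbits} and \ref{sec:primitive} use the determinant method to show that a step whose group is neither alternating nor symmetric can be chosen in $B^{O(\kappa)}$ ways, whatever its degree. Since discriminants are at least squared at each step, these exponents are summable. Section \ref{sec:proof} then shows that the remaining steps together cost little more than the largest of them.

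For primitive $G\neq A_n,S_n$ we have $d(G)=4$, so we recover Ben-Porath's bounded exponent, although not the explicit value $7$. Our proof does not use the Bombieri--Lang theorem. It does use the classification of finite simple groups, and we have not computed $C$. It gives nothing new for $A_n$ itself, where the exponent $\lceil n/2\rceil+1$ is proved in \cite{BP} for $n\geq6$ and $n/4+O(1)$ is conjectured.

Throughout, $D_F$ is the absolute value of the discriminant of a number field $F\subseteq\overline\Q$, and $\epsilon$ is an arbitrarily small positive number that may change from line to line. Implied constants may depend on $\epsilon$ and on the degrees of the fields and polynomials involved. Those in exponents, and all those in Section \ref{sec:orbits}, are absolute.

\section{Multiplicities of elements in boxes}\label{sec:boxes}

Let $F$ be a number field of degree $m$. A \emph{box} in $F$ is a set
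\[
\cA=\{x\in\fa^{-1}:\ |\sigma x|\leq R_\sigma\text{ for all }\sigma\colon F\to\CC\},
\]
specified by a nonzero ideal $\fa\subseteq\cO_F$ and real numbers $R_\sigma=R_{\bar\sigma}\geq1$. Its \emph{size} is $N\fa\prod_\sigma R_\sigma$, and its \emph{density} is the dimension of its $\Q$-span divided by $m$. Every box contains $1$.

\begin{theorem}\label{thm:box}
Let $\cA\subseteq F$ be a box of size $Y$ and density $\kappa$.
\begin{enumerate}[(i)]
\item We have $\#\cA\ll Y^\kappa$.
\item We have $\#\cA\ll Y^{1/2}+YD_F^{-1/8}$.
\item If $\cA$ generates the field $F$, then $D_F\ll Y^{4/\kappa}$.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) are analogues of the bounds of Clifford and Castelnuovo for curves. Related uses of products of short vectors appear in \cite{BSTTTZ, Vemulapalli}.

\begin{proof}
Let $\lambda_1\leq\dots\leq\lambda_m$ be the successive minima of $\fa^{-1}$ for the norm $\|x\|=\max_\sigma|\sigma x|/R_\sigma$. Exactly $\kappa m$ of them are at most $1$. A nonzero $x\in\fa^{-1}$ has $|N_{F/\Q}x|\geq1/N\fa$. This and the standard estimate for lattice points in a convex body give
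\begin{equation}\label{eq:minima}
\lambda_1\geq Y^{-1/m},\qquad \#\cA\ll\prod_i\max\{1,\lambda_i^{-1}\},
\end{equation}
and (i) follows.

Suppose that $F$ is spanned by products of $r$ elements $x\in\fa^{-1}$ with $\|x\|\leq\mu$. If $y_1,\dots,y_m$ are linearly independent products, then $|\det(\sigma y_i)|$ is at least $D_F^{1/2}(N\fa)^{-r}$ and at most $m!\prod_\sigma(\mu R_\sigma)^r$. Hence
\begin{equation}\label{eq:span}
D_F\ll(\mu^mY)^{2r}.
\end{equation}

For (ii), put $h=\lfloor m/2\rfloor+1$ and let $V$ be spanned by vectors attaining the first $h$ minima. The span $V^2$ of the products of two elements of $V$ is $F$. Otherwise $zV$ would be orthogonal to $V$ under the trace form for some $z\neq0$, contradicting $2h>m$. By \eqref{eq:span}, $\lambda_h^{-m}\ll Z:=\max\{1,YD_F^{-1/4}\}$. Since $Z\leq Y$, we conclude from \eqref{eq:minima} that
\[
\#\cA\ll Y^{(h-1)/m}Z^{1-(h-1)/m}\leq (YZ)^{1/2}.
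\]

For (iii), we use the linear Kneser theorem of Hou, Leung, and Xiang \cite{HLX}: nonzero $\Q$-subspaces $U,U'\subseteq F$ satisfy $\dim UU'\geq\dim U+\dim U'-\dim L$, where $L=\{x\in F:xUU'\subseteq UU'\}$ is the stabilizer field of $UU'$. Let $V$ be the span of $\cA$ and put $r=\lceil2/\kappa\rceil-1\geq1$. By \eqref{eq:span} it suffices to show that $V^r=F$.

If not, the stabilizer $L$ of $V^r$ is a proper subfield, so $V\not\subseteq L$. The $L$-vector space $W=VL$ then properly contains $L$, whence $\dim W-\dim L\geq\frac12\dim W\geq\kappa m/2$. As $W^r=V^r$, each $W^i$ with $1\leq i\leq r$ has stabilizer exactly $L$. Applying Kneser's theorem $r-1$ times gives $\dim V^r\geq(r+1)\kappa m/2\geq m$, a contradiction.
\end{proof}

Write $H_F$ for the multiplicative projective height relative to $F$, and $H_F(x)=H_F(1:x)$. Thus $H_E=H_F^{[E:F]}$ on points defined over $F$. The smallest box containing $y_1,\dots,y_r$ has size $H_F(1:y_1:\dots:y_r)$. Gauss's lemma and the multiplicativity of the Mahler measure $M(\cdot)$ show that if $g$ is the characteristic polynomial of $\eta\in E$ for an extension $E/F$, then its vector of coefficients satisfies
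\begin{equation}\label{eq:gauss}
H_F(g)\ll H_E(\eta).
\end{equation}

Call a box \emph{dyadic} if each $R_\sigma$ is a power of $2$. A given field contains $O(Y^\epsilon)$ dyadic boxes of size at most $Y$ with a given value of $N\fa$. The next lemma attaches boxes to all the fields of a tower using a single value of $N\fa$.

\begin{lemma}\label{lem:tower}
Let $\theta$ be a root of a primitive irreducible $f\in\Z[x]$ of degree $n$, with leading coefficient $a>0$ and $\mathrm{ht}(f)\leq B$. Let $F_0\subsetneq\dots\subsetneq F_l=\Q(\theta)$. There are dyadic boxes $\cA_i\subseteq F_i$ of size $O(B)$, whose ideals have norm $a$, and elements $\theta_i\in\cA_i$, such that $\theta_l=\theta$, $F_i=\Q(\theta_i)$, and the minimal polynomial of $\theta_{i+1}$ over $F_i$ has its coefficients in $\cA_i$.
\end{lemma}

\begin{proof}
Let $f_i$ be the monic minimal polynomial of $\theta$ over $F_i$. For every complex or $p$-adic embedding $\sigma$ of $F_i$,
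\begin{equation}\label{eq:product}
\sigma f_i=\prod_{\tau\mid\sigma}\tau f_{i+1},
\end{equation}
where $\tau$ runs over the extensions of $\sigma$ to $F_{i+1}$. Let $\fa_i^{-1}$ be the fractional ideal generated by the coefficients of $f_i$. Put $c_l=n^22^n$ and $c_i=(4c_{i+1})^n$, and define $\cA_i$ by taking $R_\sigma$ to be the least power of $2$ that is at least $c_iM(\sigma f_i)$. Since $\prod_\sigma\sigma f_i=f/a$, Gauss's lemma gives $N\fa_i=a$, and $\cA_i$ has size $O(M(f))=O(B)$.

The coefficients of $f_i$ generate $F_i$, because $\theta$ has degree at most $\deg f_i$ over the field they generate. Some linear combination $\theta_i$ of them with integer coefficients in $[0,n^2]$ therefore generates $F_i$, and it lies in $\cA_i$. For $i=l$ we take $\theta_l=\theta$ instead.

Let $b$ be a coefficient of the minimal polynomial of $\theta_{i+1}$ over $F_i$. For complex $\sigma$, \eqref{eq:product} gives $|\sigma b|\leq\prod_{\tau\mid\sigma}2R_\tau\leq c_iM(\sigma f_i)$. For $p$-adic $\sigma$, it gives $|\sigma b|_p\leq\prod_{\tau\mid\sigma}|\tau f_{i+1}|_p=|\sigma f_i|_p$ in terms of Gauss norms. Thus $b\in\cA_i$.
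\end{proof}

\section{Independent sets with small orbits}\label{sec:orbits}

The determinant method will be applied to a subset of the roots of a polynomial. We want these roots to be algebraically independent in a given family while generating a field of small degree. This leads to the following question about permutation groups.

Let $\Gamma$ be a primitive group on a set $\Omega$ of $s$ points. A \emph{configuration of rank $k\geq1$} is a family $(v_x)_{x\in\Omega}$ spanning $\CC^k$ such that $\Gamma$ preserves the collection of \emph{independent} sets, that is, of sets $I\subseteq\Omega$ for which $(v_x)_{x\in I}$ is linearly independent. No linear action of $\Gamma$ is assumed. For nonempty $I$ with pointwise stabilizer $\Gamma_{(I)}$, put
\[
\gamma(I):=\frac1s[\Gamma:\Gamma_{(I)}]^{1/|I|}\leq1.
\]

\begin{theorem}\label{thm:orbits}
There is an absolute constant $C_0$ with the following property. If $\Gamma$ is primitive and does not contain $A_s$, then there are numbers $\gamma_1\geq\dots\geq\gamma_s>0$, with $\sum_k\gamma_k\leq C_0$, such that every configuration of rank $k$ has a nonempty independent set $I$ with $\gamma(I)\leq\gamma_k$.
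\end{theorem}

By transitivity, no $v_x$ is zero. Proportionality is an invariant equivalence relation, so by primitivity any two distinct points are independent when $k\geq2$.

We begin with a version of Forster's normalization \cite{Forster}. Its use in Lemma \ref{lem:cube} is modelled on the proof of Sylvester--Gallai theorems in \cite{BDWY}. Let $P(x)$ denote the orthogonal projection onto $\CC v_x$, and give matrices the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:forster}
After a linear change of coordinates, $\overline P:=\EE_xP(x)$ satisfies $\|\overline P\|^2\leq2/k$.
\end{lemma}

\begin{proof}
The function $\Psi(A)=\EE_x\log\|Av_x\|^2$ is bounded below on $\mathrm{SL}_k(\CC)$, as one sees by averaging Hadamard's inequality over the $\Gamma$-translates of a basis. We may therefore assume that $\Psi(\mathrm{Id})$ is within $1/(2k)$ of the infimum.

The matrix $X=\mathrm{Id}/k-\overline P$ is Hermitian of trace zero. The function $\psi(t)=\Psi(e^{tX/2})$ has $\psi'(0)=\mathrm{tr}(X\overline P)=-\|X\|^2$. Also $\psi''(t)\leq\|X\|^2$, since $\psi''(t)$ is an average of variances of distributions on the eigenvalues of $X$. Hence $\psi(1)\leq\psi(0)-\|X\|^2/2$, which forces $\|X\|^2\leq1/k$. Finally, $\|\overline P\|^2=1/k+\|X\|^2$.
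\end{proof}

\begin{lemma}\label{lem:cube}
Let $T\neq1$ be normal in $\Gamma$, and let $\cC\subseteq T$ be nonempty and stable under conjugation by $\Gamma$. Suppose that $\#\cC\leq s^A$, and that for some $\omega<1$ we have $|\EE_{g\in\cC}\chi(g)|\leq\omega\chi(1)$ for all nontrivial irreducible characters $\chi$ of $T$. Then every configuration of rank $k\geq k_0(A,\omega)$ has an independent set with $\gamma(I)\leq s^{-1/2}$.
\end{lemma}

\begin{proof}
Normalize as in Lemma \ref{lem:forster}. Choose $j$ with $((1+\omega)/2)^j\leq1/(4+4Aj)$, and put $k_0=8+8Aj$. Pick $x\in\Omega$ and $g_1,\dots,g_j\in\cC$ uniformly and independently. For $e\in\{0,1\}^j$ put $w_e=g_j^{e_j}\cdots g_1^{e_1}$, and set $Q=2^{-j}\sum_eP(w_ex)$.

Regard $P$ as a unit vector in the representation $\pi$ of $T$ on matrix-valued functions on $\Omega$. Then
\[
\EE_x\langle P(w_ex),P(w_{e'}x)\rangle=\langle\pi(w_{e'}w_e^{-1})P,P\rangle.
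\]
Average over $g_1$, then over $g_2$, and so on. By Schur's lemma, the averaged operator acts on each nontrivial isotypic component as a scalar of modulus at most $\omega^{|e-e'|}$, where $|e-e'|$ is the Hamming distance. Since $\Gamma$ is primitive, $T$ is transitive, so the trivial component of $P$ is $\overline P$. Therefore
\[
\EE\|Q\|^2\leq\frac2k+\Big(\frac{1+\omega}2\Big)^j\leq\frac1{2+2Aj}.
\]

As $Q$ is Hermitian of trace $1$, its rank is at least $\|Q\|^{-2}$. For some choice of $x,g_1,\dots,g_j$, the points $w_ex$ thus contain an independent set $I$ with $|I|\geq2+2Aj$. The subgroup that fixes $x$ and centralizes each $g_i$ has index at most $s^{1+Aj}$, and it fixes $I$ pointwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
We may assume that $s$ is large, since otherwise we take every $\gamma_k=1$. Write $|\Gamma|=s^b$. By Mar\'oti's theorem \cite{Maroti}, either $b\ll\log s$, or
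\begin{equation}\label{eq:cameron}
A_m^r\subseteq\Gamma\subseteq S_m\wr S_r,\qquad s=\binom mt^r,\qquad m\geq5,\quad t\leq m/2,\quad rt\geq2,
\end{equation}
with $\Omega$ the set of $r$-tuples of $t$-subsets of $\{1,\dots,m\}$. In the latter case $b\leq m+r$, so in both cases $b\ll\sqrt s$.

For $k\geq4b$, take $I$ to be a basis and $\gamma_k=s^{b/k-1}$. These numbers are at most $s^{-3/4}$, and at most $3/s$ once $k\geq b\log s$, so their sum is $O(1)$. It now suffices to find nonincreasing bounds with sum $O(1)$ in the range $k<4b$. Indeed, raising them to $s^{-3/4}$ where necessary makes the whole sequence nonincreasing at a cost of $O(1)$. We use the trivial bound $1$ for boundedly many initial values of $k$.

\emph{Case 1: \eqref{eq:cameron} holds with $rt\geq3$.} Take two points that differ by exchanging one element of one subset. Each point has at most $rtm$ such neighbors, so this pair has $\gamma(I)\leq(rtm/s)^{1/2}$. From $s\geq2^{rt}$ and $s\gg m^{\min\{rt,6\}}$ we get $s\gg(rtm)^3$. Thus $\gamma(I)\ll1/b$ for every $k\geq2$, as required.

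\emph{Case 2: \eqref{eq:cameron} holds with $rt=2$.} Here $\Omega$ is the edge set of $K_m$ or $K_{m,m}$, and $\Gamma$ is transitive on vertices, in the bipartite case by primitivity. A vertex stabilizer induces at least the alternating group on the star of edges at that vertex. It is thus transitive on the subsets of the star of each size. Hence there is $\rho$ such that any $\rho$ edges of any star form a basis for the span of that star.

The edges of a subgraph $K_{\rho+1}$, respectively $K_{\rho,\rho}$, span the stars at its vertices, and these stars contain $\rho$ edges of every other star. Consequently $k\leq\rho^2$. For $k\geq2$, a set $I$ of $\rho$ edges in one star has
\[
\gamma(I)\leq\frac{(2m^{\rho+1})^{1/\rho}}s\ll m^{-1+1/\max\{2,\sqrt k\}}.
\]
This is $O(m^{-1/2})$ always and $O(1/m)$ for $k\geq(\log m)^2$, so its sum over $k<4b$ is $O(1)$.

\emph{Case 3: $b\ll\log s$.} It is enough to obtain $\gamma(I)\ll s^{-1/5}$ whenever $k$ exceeds an absolute constant. By the O'Nan--Scott theorem \cite[Theorem 4.1A]{DM}, either $\Gamma$ preserves a product structure $\Omega=\Delta^r$ with $r\geq2$, or its socle $T$ has order at most $s^2$, or $T$ is nonabelian simple.

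In the product case, two points differing in one coordinate have $\gamma(I)\leq(r|\Delta|/s)^{1/2}\ll s^{-1/5}$. Whenever $|T|\leq s^{O(1)}$, Lemma \ref{lem:cube} applies with $\cC=T$ and $\omega=0$. If $T=A_m$, then $m\geq7$ because $s$ is large, and $m\ll(\log s)^2$ because $b\ll\log s$. For a $3$-cycle $g$ and a point $x\neq gx$, the set $I=\{x,gx\}$ has $\gamma(I)\leq(m^3/s)^{1/2}$.

It remains to treat $T$ of Lie type, say of untwisted rank $\ell$ over $\mathbb F_q$. The lower bounds of Landazuri and Seitz \cite{LS} for character degrees give $\log s\gg\ell\log q$. If $\ell\leq8$, then $|T|\leq s^{O(1)}$. Otherwise $T$ is classical, with natural module of dimension at most $2\ell+1$ over a field of order at most $q^2$. Let $\cC$ consist of the nonidentity elements of $T$ represented by a matrix $u$ with $\mathrm{rank}(u-1)\leq2$. This set contains the long root elements, is stable under $\mathrm{Aut}(T)$, and has at most $q^{O(\ell)}\leq s^{O(1)}$ elements. By Gluck's theorem \cite{Gluck}, there is an absolute $\omega<1$ with $|\chi(g)|\leq\omega\chi(1)$ for all $g\neq1$ and all nontrivial irreducible $\chi$. Lemma \ref{lem:cube} applies once more.
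\end{proof}

\section{Primitive Galois groups over a varying base field}\label{sec:primitive}

We can now bound the number of polynomials defining a single step. The uniformity in $F$ and the factor $\kappa$ in the exponent are both needed later.

\begin{theorem}\label{thm:relative}
There is an absolute constant $C_1$ with the following property. Let $F$ have degree $m$, let $\cA\subseteq F$ be a box of size at most $Y$ and density $\kappa$, and let $\Gamma\subseteq S_s$ be primitive and not contain $A_s$. Consider the monic $g\in F[x]$ of degree $s$ with coefficients in $\cA$, with Galois group $\Gamma$ over $F$, and with roots of degree $ms$ over $\Q$. Their number is $O_{m,s}(Y^{C_1\kappa})$.
\end{theorem}

We may assume that $Y$ is large. For each $g$, the polynomial $g^*=N\fa\prod_\sigma\sigma g$ lies in $\Z[x]$, is irreducible over $\Q$, and has Mahler measure $O(Y)$. Its roots therefore have absolute Weil height $O(Y^{1/(ms)})$. Call a prime \emph{good} for $g$ if it does not divide the nonzero integer $N\fa\cdot\mathrm{Disc}(g^*)\ll Y^{2ms}$. The roots are integral at a good prime, and the splitting field of $g^*$ is unramified there.

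Let $\gamma_k$ be as in Theorem \ref{thm:orbits}, and set
\[
\gamma_{s+1}=0,\qquad\delta=\frac1{ms^2},\qquad\delta_k=\frac{12(\gamma_k-\gamma_{k+1})}m+\delta.
\]
Only $O(1)$ primes $p\geq Y^\delta$ fail to be good for a given $g$. We may thus choose disjoint sets of $O(1)$ primes in the intervals $[Y^{\delta_k},2Y^{\delta_k}]$, each containing a good prime for every $g$. After dividing the polynomials into $O(1)$ classes, we may assume that distinct primes $p_k\in[Y^{\delta_k},2Y^{\delta_k}]$, for $1\leq k\leq s$, are good for all of them. Note that
\begin{equation}\label{eq:modulus}
p_kp_{k+1}\cdots p_s\geq Y^{12\gamma_k/m+\delta}.
\end{equation}

Order the roots of each $g$ as a point $\alpha\in\overline\Q^s$ on which $\mathrm{Gal}(\overline\Q/F)$ acts through $\Gamma$, and let $\cS$ be the set of these points. For each prime $\fp$ of $F$, fix a place $w_\fp$ of $\overline\Q$ above it. Two points of $\cS$ are \emph{congruent modulo $p$} if they have the same reduction at $w_\fp$ for every $\fp\mid p$.

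\begin{lemma}\label{lem:classes}
Let $Z\subseteq\mathbb A^s_F$ be an irreducible closed subvariety of dimension at most $k$ and degree $O(1)$. Then $\cS\cap Z$ meets $O(p_k^{k\kappa m})$ congruence classes modulo $p_k$.
\end{lemma}

\begin{proof}
Write $p=p_k$. Let $W$ be the image of $Z$ under the finite map from roots to coefficients. It has dimension at most $k$ and degree $O(1)$. For each $\fp\mid p$, the same holds for the reduction of its projective closure modulo $\fp$, by flatness. Let $W'\subseteq\mathbb A^s_{\overline{\mathbb F}_p}$ be the union of the affine parts of these reductions.

The closure of $W'$ meets the hyperplane at infinity in dimension at most $k-1$. We may successively choose linear forms $\ell_1,\dots,\ell_k$ over $\mathbb F_p$ that cut this intersection down to the empty set. Indeed, each choice must avoid $O(1)$ proper subspaces of $\mathbb F_p^s$, and $p$ is large. The fibers of $(\ell_1,\dots,\ell_k)$ on $W'$ are then finite, and so have $O(1)$ points by B\'ezout's theorem.

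Lift the forms to $\Z$. Their values on the coefficient vector of $g$ lie in the group $\Lambda$ generated by $\cA$, which is free of rank $\kappa m$. There are $p^{k\kappa m}$ possibilities for these values modulo $p\Lambda$. Each leaves $O(1)$ possibilities for the reductions of $g$ at all $\fp\mid p$, and hence for those of $\alpha$.
\end{proof}

The next lemma is an instance of the $p$-adic determinant method of Heath-Brown \cite{HB}, which goes back to Bombieri and Pila \cite{BombieriPila}. The use of several primes at once follows Salberger \cite{Salberger}.

\begin{lemma}\label{lem:determinant}
Suppose that $\gamma(I)\leq\gamma_k$, and that the points of $\cT\subseteq\cS$ are congruent to one another modulo each of $p_k,\dots,p_s$. Then some nonzero $\Phi\in F[x_i:i\in I]$ of degree $O(1)$ vanishes on $\cT$.
\end{lemma}

\begin{proof}
Put $j=|I|$, $N=[\Gamma:\Gamma_{(I)}]$, $D=60N$, and $R=D^j$. Let $\mathcal U$ be the set of tuples $(\alpha_{\tau(i)})_{i\in I}$ with $\alpha\in\cT$ and $\tau\in\Gamma$. It is stable under $\mathrm{Gal}(\overline\Q/F)$. The space of polynomials of degree less than $D$ in each variable that vanish on $\mathcal U$ is therefore defined over $F$. Suppose that this space is zero. Then the $R$ monomials, evaluated at some $R$ points $\beta\in\mathcal U$, have a nonzero determinant $\Delta$.

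Let $w$ be a place above $p\in\{p_k,\dots,p_s\}$. The set $\mathcal U$ has at most $N$ distinct reductions at $w$. This is clear for $w=w_\fp$, and follows for the other places by Galois stability. Choose a representative $\beta_0$ for each reduction. As $p$ is unramified, every point has the form $\beta=\beta_0+py$ with $y$ integral at $w$. By Taylor expansion, its row in the determinant is
\[
\sum_{\nu\in\Z_{\geq0}^j}p^{|\nu|}y^\nu r_{\beta_0,\nu},
\]
where the rows $r_{\beta_0,\nu}$ are integral at $w$ and depend only on $(\beta_0,\nu)$. On expanding $\Delta$ multilinearly, only terms with $R$ distinct pairs $(\beta_0,\nu)$ survive.

Put $u=\lceil jD/(6N^{1/j})\rceil$. Since $j!\geq(j/e)^j$, the number of pairs with $|\nu|<u$ is at most
\[
N\binom{u-1+j}{j}\leq\Big(\frac{eD}6+eN^{1/j}\Big)^j\leq\frac R2.
\]
Hence $|\Delta|_w\leq|p|_w^{uR/2}$. At every other place, $|\Delta|_w\leq\prod_\beta\prod_i\max\{1,|\beta_i|_w\}^D$, with an additional factor $R!$ if $w$ is archimedean. The product formula now gives
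\[
(p_k\cdots p_s)^{uR/2}\ll Y^{RjD/(ms)}.
\]
Thus $p_k\cdots p_s\ll Y^{12\gamma(I)/m}$, which contradicts \eqref{eq:modulus} for large $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
We prove the following by induction on $k$. Let $Z\subseteq\mathbb A^s_F$ be closed and irreducible over $F$, of dimension at most $k$ and degree $O(1)$. If the points of $\cT\subseteq\cS\cap Z$ are congruent modulo each of $p_{k+1},\dots,p_s$, then
\[
\#\cT\ll\prod_{i\leq k}p_i^{i\kappa m}.
\]
This is clear for $k=0$. For $k\geq1$, divide $\cT$ into classes modulo $p_k$. By Lemma \ref{lem:classes} and induction, it suffices to place each class on $O(1)$ subvarieties defined over $F$, of degree $O(1)$ and dimension less than $k$. We may assume that $\dim Z=k$.

Since $Z$ is defined over $F$, it contains $\Gamma\alpha$ for every $\alpha\in\cT$. If $\tau Z\neq Z$ for some $\tau\in\Gamma$, then $\cT\subseteq Z\cap\tau Z$, and B\'ezout's theorem gives what we need.

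Otherwise $\Gamma$ acts on the function field $F(Z)$ by permuting the coordinates, so it preserves algebraic independence among them. In characteristic zero, this is the same as linear independence of their differentials in the $k$-dimensional space $\Omega_{F(Z)/F}$. After embedding $F(Z)$ in $\CC$, the $dx_i$ form a configuration of rank $k$. Theorem \ref{thm:orbits} provides an independent set $I$ with $\gamma(I)\leq\gamma_k$, and Lemma \ref{lem:determinant} provides a polynomial $\Phi$ vanishing on the class. As $I$ is independent, $\Phi$ does not vanish on $Z$. B\'ezout's theorem completes the induction.

Taking $Z=\mathbb A^s$, we find that $\#\cS\ll Y^{\kappa m\sum_kk\delta_k}\leq Y^{(12C_0+1)\kappa}$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

Put $d=d(G)$. By a step of fields we mean a proper extension $E/F$ with no intermediate field. Let $\cF$ be the set of number fields of degree at most $n$ in which every step $E/F$ between subfields has one of the following types:
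\begin{enumerate}[(a)]
\item $[E:F]\leq d$;
\item the Galois group of the normal closure of $E/F$, which is primitive of degree $[E:F]$, does not contain the alternating group of that degree;
\item $E$ lies in the normal closure of $F/\Q$.
\end{enumerate}
The set $\cF$ is closed under taking subfields, and it contains every degree $n$ field with group $G$. To see the latter, suppose that (a) and (b) fail for the step corresponding to $H'\subset H''$. The core of $H''$ then induces a normal subgroup of $A_s$ or $S_s$ not containing $A_s$, where $s>d\geq4$. This subgroup is trivial, which gives (c).

We first need a rough count of these fields. The argument for type (a) is a relative form of the method of \cite{EV, Couveignes, LT2}, and the reduction to steps is as in \cite{LO}.

\begin{proposition}\label{prop:fields}
There is a number $\beta$ with $1\leq\beta\leq C_2(\log d)^2$, where $C_2$ is absolute, such that $O(X^\beta)$ fields $K\in\cF$ have $D_K\leq X$.
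\end{proposition}

\begin{proof}
In a chain of steps from $\Q$ to $K$, the successive discriminants, read downward, are at most $X,X^{1/2},X^{1/4},\dots$. It therefore suffices to show that a given field $F$ of degree $m$ has $\ll X^{O((\log d)^2)}$ steps $E/F$ of each type with degree $s$ and $D_E\leq X$. There are $O(1)$ of type (c).

By \cite{BSTTTZ}, $\cO_E$ has a $\Z$-basis all of whose conjugates are $O(\lambda)$, where $\lambda=X^{1/(ms)}$. A bounded integer combination of this basis generates $E$ over $\Q$. Its minimal polynomial over $F$ has coefficients in a fixed box of size $O(X)$. Theorem \ref{thm:relative} thus gives $O(X^{C_1})$ steps of type (b).

For type (a), put $r=\lceil\log_2s\rceil$. On $(\mathbb A^r)^s$ consider the functions $t_\mu=\sum_{i=1}^s\mu(z_i)$, where $\mu$ is a monomial of degree at most $3$ in each variable. If $z_1,\dots,z_s$ are distinct points of $\{0,1\}^r$, Hermite interpolation shows that the differentials of the $t_\mu$ span the cotangent space. We may thus fix $rs$ of these functions whose Jacobian $J$ is not identically zero.

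Choose $\xi\in\cO_E^r$, with bounded coordinates in our basis, so that $J$ is nonzero at the tuple of the $s$ conjugates of $\xi$ over $F$. These conjugates are then distinct, so $E=F(\xi)$. The value of each $t_\mu$ at the tuple lies in $\cO_F$ and has conjugates $O(\lambda^{3r})$. By Theorem \ref{thm:box}(i), there are $O(\lambda^{3rm\cdot rs})=O(X^{3r^2})$ possible systems of values. Each has $O(1)$ isolated preimages by B\'ezout's theorem, and our tuple is one of them.
\end{proof}

We turn to the polynomials, assuming as we may that $B$ is large. At the cost of a factor $O(B^2)$, we restrict to primitive polynomials with a fixed leading coefficient $a>0$. By Lemma \ref{lem:tower} and Theorem \ref{thm:box}(i), a given field $K$ is generated by $O(B^{1+\epsilon})$ of their roots $\theta$. It remains to show that $\ll B^{d+O(1)}$ fields $K$ arise.

Put $y=d/(8\beta)$. Among the subfields of $K$ with discriminant at most $B^y$, let $F_0$ be one of largest degree. By Proposition \ref{prop:fields}, there are $O(B^{d/8})$ possibilities for $F_0$, so we may assume that $F_0\neq K$. Choose a chain of steps $F_0\subsetneq F_1\subsetneq\dots\subsetneq F_l=K$. We may regard the degrees $n_i=[F_i:\Q]$ and $s_i=[F_{i+1}:F_i]$ as fixed.

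Let $\cA_i$ and $\theta_i$ be as in Lemma \ref{lem:tower}, and let $\kappa_i$ be the density of $\cA_i$. For $i\geq1$, the choice of $F_0$ gives $D_{F_i}>B^{2^{i-1}y}$, while Theorem \ref{thm:box}(iii) gives $D_{F_i}\leq B^{5/\kappa_i}$. Hence
\begin{equation}\label{eq:decay}
\kappa_i\leq\frac{80\beta}{2^id}\qquad(i\geq1).
\end{equation}
Given $F_i$, there are $O(B^\epsilon)$ choices for $\cA_i$. Given both, the number of choices for $F_{i+1}$ is
\begin{equation}\label{eq:step}
\ll\begin{cases}(\#\cA_i)^{s_i}&\text{if }s_i\leq d,\\ B^{C_1\kappa_i}&\text{if }s_i>d.\end{cases}
\end{equation}
The first bound counts the minimal polynomials of $\theta_{i+1}$ over $F_i$. The second is Theorem \ref{thm:relative} for type (b), and is trivial for type (c).

By \eqref{eq:decay}, \eqref{eq:step}, and Theorem \ref{thm:box}(i), the steps above $F_1$ contribute $B^{O(\beta)}$ in all. The number of fields $K$ is thus $\ll B^{d/8+s_0+O(\beta)}$ if $s_0\leq d$, and $\ll B^{d/8+O(\beta)}$ otherwise. This suffices if $d$ is absolutely bounded, if $s_0\leq d/2$, or if $s_0>d$. From now on we assume that
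\begin{equation}\label{eq:critical}
d\geq160\beta,\qquad d/2<s_0\leq d.
\end{equation}

In this last case we show that if the boxes higher in the tower have many points, then $F_1$ has an unusually small generator. For $i\geq1$ put
\[
h_i=\big\lfloor\max\{n_0,n_i/d^2\}\big\rfloor+1\leq n_i,
\]
and let $\mu_i$ be the $h_i$-th successive minimum of the norm attached to $\cA_i$. Let $T$ be the largest power of $2$ not exceeding $\max\{1,\mu_1^{-n_1},\dots,\mu_l^{-n_l}\}$. By \eqref{eq:minima} we have $1\leq T\ll B$, so we may fix $T$ at the cost of a factor $O(\log B)$.

Treating the minima of index less than $h_i$ separately in \eqref{eq:minima}, we obtain
\[
\#\cA_i\ll B^{z_i}T^{\kappa_i},\qquad z_i=\min\Big\{\kappa_i,\frac{h_i-1}{n_i}\Big\}\leq\frac{n_0}{n_i}+\min\{\kappa_i,d^{-2}\}\leq\frac{2^{2-i}+\sqrt{\kappa_i}}d.
\]
By \eqref{eq:decay} and \eqref{eq:critical}, we have $\sum_{i\geq1}dz_i\leq7$ and $\sum_{i\geq1}d\kappa_i\leq80\beta\leq d$. It follows from \eqref{eq:step} that the number of fields $K$ above a given $F_1$ is
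\begin{equation}\label{eq:above}
\ll B^{O(1)}T^{80\beta}.
\end{equation}

\begin{lemma}\label{lem:generator}
Under \eqref{eq:critical}, we have $F_1=F_0(\eta)$ for some $\eta$ with $H_{F_1}(\eta)\ll B/T$.
\end{lemma}

\begin{proof}
If $T=1$, take $\eta=\theta_1$. Otherwise choose $i\geq1$ with $\mu_i^{n_i}\leq1/T$, and put $h=h_i$. Let $x_1,\dots,x_h$ be linearly independent vectors attaining the first $h$ minima for $\cA_i$. Then
\[
H_{F_i}(x_1:\dots:x_h)\ll B/T.
\]
Let $E$ be the field generated by the ratios $x_j/x_1$, and put $u=[F_i:E]$. Since $[E:\Q]\geq h>n_0$, the choice of $F_0$ forces $D_E>B^y$.

On the other hand, the smallest box in $E$ containing the ratios has size $O(B^{1/u})$ and density at least $hu/n_i\geq u/d^2$. Theorem \ref{thm:box}(iii) gives $D_E\leq B^{5d^2/u^2}$. Thus $u^2<5d^2/y=40\beta d\leq d^2/4$, and so $u<s_0$.

Some bounded integer combination $\xi$ of the ratios generates $E$, and $H_{F_i}(\xi)\ll B/T$. Let $g$ be the characteristic polynomial of $\xi$ for $F_i/F_1$. If $g$ had coefficients in $F_0$, then the characteristic polynomial of $\xi$ for $F_i/\Q$ would be an $s_0$-th power. This is impossible, as it is the $u$-th power of an irreducible polynomial. Hence some coefficient $\eta$ of $g$ lies outside $F_0$. It generates $F_1$ over $F_0$ because there is no intermediate field, and \eqref{eq:gauss} bounds its height.
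\end{proof}

By \eqref{eq:gauss} again, the minimal polynomial of $\eta$ over $F_0$ has its coefficients in a dyadic box of size $O(B/T)$. There are $O(B^{1+\epsilon})$ such boxes in $F_0$. Theorem \ref{thm:box}(ii) therefore bounds the number of pairs $(F_0,F_1)$ by a constant times
\[
B^{1+\epsilon}\sum_{\substack{F_0\in\cF\\ D_{F_0}\leq B^y}}\Big((B/T)^{d/2}+(B/T)^dD_{F_0}^{-d/8}\Big)\ll B^{d+1+\epsilon}T^{-d/2}.
\]
Here we used that the sum has $O(B^{d/8})$ terms, and that $\sum_{F_0}D_{F_0}^{-d/8}$ converges by Proposition \ref{prop:fields}, since $d/8>\beta$. Multiplying by \eqref{eq:above} and using $80\beta\leq d/2$, we obtain $\ll B^{d+O(1)}$ fields $K$. This proves Theorem \ref{thm:general}. \qed

\section{Further examples}\label{sec:examples}

We first deduce the other two theorems of the introduction.

\begin{proof}[Proof of Theorems \ref{thm:factors} and \ref{thm:order}]
Write a polynomial counted by $P_n^*(B;G)$ as $cf_1\cdots f_r$, with $c\in\Z$ and each $f_i$ primitive and irreducible. The Galois group of $f_i$ is a quotient of $G$, so it has no alternating step of degree greater than $d$. Place each $M(f_i)$ in a dyadic interval $[B_i,2B_i)$, noting that $\prod_iB_i\ll B$. By Theorem \ref{thm:general}, there are $O(\prod_iB_i^{d+C})=O(B^{d+C})$ choices for the $f_i$. The choices of $c$ and of the intervals are absorbed by increasing $C$. This proves Theorem \ref{thm:factors}.

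If $A_t$ is a composition factor of $G$, then $t!\leq2|G|$. Theorem \ref{thm:order} now follows from Stirling's formula.
\end{proof}

To see that the exponent in Theorem \ref{thm:factors} cannot be taken below $d$, suppose that $d\mid n$. Consider $g(x^{n/d})$, where $g$ is the generic monic polynomial of degree $d$. It is irreducible, and its Galois group $G$ has a solvable normal subgroup with quotient $S_d$. By Hilbert's irreducibility theorem, almost all integral specializations have this group, so $P_n(B;G)\gg B^d$. Together with Theorem \ref{thm:factors}, this gives the following.

\begin{theorem}
Let $d\geq4$ divide $n$. Consider the monic irreducible $f\in\Z[x]$ of degree $n$ and height at most $B$ that can be solved by successively extracting radicals and solving equations of degree at most $d$. Their number is $\gg_nB^d$ and $\ll_nB^{d+C}$.
\end{theorem}

The upper bound holds for every $n$, since each composition factor of such a Galois group is cyclic or a section of $S_d$. In particular, polynomials solvable by radicals have an absolutely bounded exponent. For an iterated wreath product $S_{s_1}\wr\dots\wr S_{s_l}$, and for each of its subgroups, the exponent is at most $\max_is_i+O(1)$, however large $l$ may be.

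Finally, Theorem \ref{thm:general} can be much stronger than Theorem \ref{thm:factors}. Let $G$ be an iterated wreath product, in its imprimitive action, of primitive groups none of which contains the alternating group of its degree. The steps of $G$ are its factors, so $d(G)=4$ and the exponent is absolutely bounded. This applies, for instance, when each factor is a large symmetric group acting on unordered pairs.

\end{document}
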